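\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\pp}{\mathsf p}
\newcommand{\ep}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Critical behavior of a nonlinear stochastic heat equation\\
over large intervals and long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
$\partial_tu=\frac12\partial_x^2u+(\frac1{24}+\ep-g(u))u+u\dot W$,
where $\dot W$ is space-time white noise and $g$ is a saturation term, on $\R$ and on
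$[-L,L]$ with Dirichlet, Mixed or Neumann boundary conditions. We establish the scaling
laws predicted by physicists for its phase transition at $\ep=0$. Every moment of the
solution on $\R$ equals $\min(t^{2/3},\ep^{-1})^{-\beta+o(1)}$, where $\beta$ is a
universal exponent, defined by the directed landscape, and $1<\beta\le2$. The
localization error, taken uniformly over all times, is of order $L^{-\beta+o(1)}$ at the
critical point (for Dirichlet conditions), and is smaller than any power of $\ep$ when
$L\ge\ep^{-1-\eta}$. We also identify the scaling limit of $\log u$. The main step is to
show that at a fixed time, this limit stays away from the wall created by the nonlinearity.
\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of a nonlinear stochastic heat equation on $\R$,
and the length that an interval must have in order to reproduce this behavior at all times.
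For $\ep\in[0,1]$ and a nondecreasing function $g$ with $g(0)=0$, let $u$ solve
\begin{equation}\label{spde}
\partial_tu=\tfrac12\partial_x^2u+\big(\tfrac1{24}+\ep-g(u)\big)u+u\,\dot W,
\qquad u(0,\cdot)=u_0,
\end{equation}
on $\R_+\times\R$, where $\dot W$ is space-time white noise. The choices $g(v)=v$ and
$g(v)=v^2$ give the Fisher--KPP and Ginzburg--Landau equations with multiplicative noise.
We write $u_L$ for the solution on $D_L=[-L,L]$, with the same noise and initial condition,
under one of the conditions
\begin{description}
\item[\rm Dbc] $u_L(t,-L)=u_L(t,L)=0$;
\item[\rm Mbc] $u_L(t,-L)=\partial_xu_L(t,L)=0$;
\item[\rm Nbc] $\partial_xu_L(t,-L)=\partial_xu_L(t,L)=0$.
\end{description}
The constant $\frac1{24}$ compensates the typical exponential decay of the equation without
drift \cite{ACQ}, so $\ep$ is the distance to the threshold between extinction and survival.

For Lipschitz coefficients, Candil, Dalang and Sanz-Sol\'e \cite{CDS} bound the
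$L^q(\Omega)$-norm of the \emph{localization error} $u(t,x)-u_L(t,x)$ by
$C_T\exp(-c(L-|x|)^2/t)$, for $t\le T$. This bound reflects the Gaussian tail of the heat
kernel, and it gives no information when $T\to\infty$. An estimate that is valid for all
times must instead involve the correlation length of the equation, and this length diverges
at a phase transition.

The transition of \eqref{spde} defines the \emph{multiplicative noise universality class}
of Grinstein, Mu\~noz and Tu \cite{GMT,TGM}. It also describes nonequilibrium wetting
\cite{HLMP} and the synchronization of extended chaotic systems \cite{AP}. Viewing $\log u$
as a Kardar--Parisi--Zhang (KPZ) interface below a wall, the authors of \cite{GMT,TGM}
predicted a correlation length $\ep^{-1}$ and a relaxation time $\ep^{-3/2}$. They also
predicted that $E[u]$ behaves like $\ep^\beta$ in the stationary regime and like
$t^{-2\beta/3}$ at $\ep=0$, with a new exponent $\beta$ larger than one. Simulations give
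$\beta\approx1.78$ \cite{KKKGH}. The rigorous results that we know of concern a fixed torus.
There, Khoshnevisan, Kim, Mueller and Shiu \cite{KKMS} prove survival for weak noise and
extinction for strong noise, and \cite{KKM} compares the second regime with the linear
equation and asks what happens on $\R$. We know of no earlier rigorous result on the
critical exponents.

We prove these predictions. The exponent $\beta$ exists, lies in $]1,2]$, and depends neither
on $g$ nor on the order of the moment (Theorem \ref{t1}). The interval $D_L$ reproduces the
line uniformly in time if $L\ge\ep^{-1-\eta}$, and under Dbc it fails to do so if
$L\le c_0\ep^{-1}$ (Theorem \ref{t2}). Finally, $\log u$ has a scaling limit, given by a
max-min formula in the directed landscape of \cite{DOV} (Theorem \ref{t3}).

From the linear theory we use Wu's convergence theorem \cite{Wu} and the tail estimates of
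\cite{CGH}. As for arm exponents in planar percolation \cite{Kesten,SW}, the exponent is
transferred from the limit to the equation one scale at a time, and the difficulty is to
join consecutive scales. We do this by proving that at a fixed time, the limiting interface
does not touch the wall. The quantitative form of this fact is the strict inequality
$\beta>1$. The same fact shows that the solution forgets its initial and boundary data.

Section \ref{s2} treats the limiting problem. The hypotheses and results are in Section
\ref{s3}, and the proofs are in Sections \ref{s4} and \ref{s5}. Section \ref{s6} compares
$u_L$ with $u$ up to times of order almost $L^{3/2}$. Auxiliary results are collected in the
Appendix. The letters $c,C$ denote positive constants that may change from line to line.

\section{The zero temperature case}\label{s2}

On large scales, the term $g(u)$ should act on $\log u$ as an impenetrable wall at height
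$0$, and integrals should turn into suprema. We begin with the problem obtained in this way.

Let $\cL(s,y;t,x)$, $s<t$, be the directed landscape \cite{DOV}, normalized so that its mean
has the parabolic term $-(x-y)^2/(2(t-s))$. The length $\len(\gamma;s,t)$ of a continuous
path is the infimum of $\sum_j\cL(t_j,\gamma(t_j);t_{j+1},\gamma(t_{j+1}))$ over partitions
of $[s,t]$. It is additive in time. A \emph{geodesic} is a path whose length on each
subinterval equals the value of $\cL$ at the endpoints. We use the following facts.

\begin{description}
\item[\rm(L1)] $\cL$ is continuous, is independent over disjoint time intervals, and
satisfies $\cL(s,y;t,x)=\max_z[\cL(s,y;\sigma,z)+\cL(\sigma,z;t,x)]$. Its law is invariant
under translations, under time reversal, and under the scaling of height, space and time by
$\lambda,\lambda^2,\lambda^3$. Any two points at different times are joined by a geodesic
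\cite{DOV}.
\item[\rm(L2)] For $T,\eta>0$, there is a random variable $\Xi$ with
$P(\Xi>A)\le Ce^{-cA^{3/2}}$ such that, for $0\le s<t\le T$ and all $x,y$
\cite[Corollary 10.7]{DOV},
\[
\Big|\cL(s,y;t,x)+\tfrac{(x-y)^2}{2(t-s)}\Big|\le\Xi\,(t-s)^{1/3-\eta}\log^2(2+|x|+|y|).
\]
\item[\rm(L3)] $\cL(0,0;1,0)$ has a rescaled GUE Tracy--Widom law, which has full support
and negative mean. The process $x\mapsto\sup_y\cL(0,y;t,x)$ is a rescaled Airy$_1$ process
\cite{MQR,NQR}. It is stationary and ergodic \cite{Pu}, and its marginal law has full support.
\item[\rm(L4)] If $B$ is an independent two-sided standard Brownian motion, then the
increments of $y\mapsto\sup_x[\cL(s,y;t,x)+B(x)]$ have the same law as those of $B$
\cite{MQR,NQR}.
\end{description}
Consider paths through $(\frac13,0)$ and $(\frac23,0)$. By (L1) and (L3), for all $a,D>0$,
\begin{equation}\label{pos}
P\Big(\inf_{|x|,|y|\le D}\cL(0,y;1,x)>a\Big)>0.
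\end{equation}

For $\alpha\ge0$, let $\cL^\alpha$ and $\len^\alpha$ be obtained by adding $\alpha(t-s)$.
For $f:\R\to[-\infty,0]$, define
\begin{equation}\label{wall}
\cF^\alpha_{s,t}f(x)=\sup_{\gamma:\,\gamma(t)=x}\min\Big\{f(\gamma(s))+\len^\alpha(\gamma;s,t),
\ \inf_{s\le\sigma\le t}\len^\alpha(\gamma;\sigma,t)\Big\}.
\end{equation}
We omit $\alpha$ when it is $0$. These operators take values in $[-\infty,0]$, commute with
maxima, and satisfy $\cF^\alpha_{s,t}=\cF^\alpha_{\sigma,t}\cF^\alpha_{s,\sigma}$. Moreover,
$\cF_{s,t}f$ is at most the free evolution $\cG_{s,t}f(x)=\sup_y[f(y)+\cL(s,y;t,x)]$.
Suppose that $\omega\ge0$ and that $\cL^\alpha(s,y;\sigma,z)\le\omega$ for all
$\sigma\in\,]s,t]$ and all $z$. Taking a geodesic in \eqref{wall} gives
\begin{equation}\label{geo}
\cF^\alpha_{s,t}f(x)\ge\min(f(y),-\omega)+\cL^\alpha(s,y;t,x).
\end{equation}

For $a\ge0$ and a closed interval $I$ with nonempty interior, possibly $I=\R$, let $f_{a,I}$
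equal $-a$ on $I$ and $-\infty$ elsewhere.

\begin{lemma}\label{approx}
Fix $t>0$ and $f=f_{a,I}$. For $m\ge1$ and $D\le\infty$, set $t_j=jt/m$, $\phi^D_0=f$ and
\[
\phi^D_{j+1}(x)=0\wedge\sup_{|y|\le D}\big[\phi^D_j(y)+\cL^\alpha(t_j,y;t_{j+1},x)\big].
\]
Let $K$ be compact. Almost surely, for $D$ large enough, $\phi^D_m=\phi^\infty_m$ on $K$ for
all $m$, and $\phi_m^\infty\to\cF^\alpha_{0,t}f$ uniformly on $K$. In particular,
$\cF^\alpha_{0,t}f$ is continuous.
\end{lemma}

\begin{proof}
The number $\phi^\infty_m(x)$ is the supremum over $y_0,\dots,y_m=x$ of
$\min\{f(y_0)+S_0,S_1,\dots,S_m\}$, where
$S_i=\sum_{j\ge i}\cL^\alpha(t_j,y_j;t_{j+1},y_{j+1})$. It is therefore at least
$\cF^\alpha_{0,t}f(x)$, which is bounded below on $K$ by \eqref{geo} and (L2). Since
$S_i\le\cL^\alpha(t_i,y_i;t,x)$, (L2) confines all nearly optimal sequences to a bounded set
that does not depend on $m$. On this set, \eqref{geo} applies to each step with some
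$\omega=\omega_m\to0$. Iterating it gives $\cF^\alpha_{0,t}f\ge\phi^\infty_m-\omega_m$ on $K$.
\end{proof}

Let $\fh(t,x)=\cF_{0,t}0\,(x)$. Since $\cF_{0,t}0\le\cF_{s,t}0$, the profile $\fh(t,\cdot)$
decreases stochastically in $t$. The probability of approaching the wall is measured by
\begin{equation}\label{pdef}
\pp(\delta)=P\Big(\sup_{|x|\le\delta^2}\fh(1,x)\ge-\delta\Big).
\end{equation}

\begin{prop}\label{bounds}
We have $\displaystyle 2<\liminf_{\delta\downarrow0}\frac{\log\pp(\delta)}{\log\delta}
\le\limsup_{\delta\downarrow0}\frac{\log\pp(\delta)}{\log\delta}\le4$.
\end{prop}

\begin{proof}
We start with the last inequality. Fix a small $\eta>0$. For some $C$, with positive
probability, $\fh(1,0)+\cL(1,0;2,0)\ge1$, $\Xi\le C$, and a geodesic $\gamma$ from $(1,0)$
to $(2,0)$ stays in $[-C,C]$. Divide $[1,2]$ into $m$ equal steps, and apply \eqref{geo}
along $\gamma$ with $\omega=m^{-1/3+2\eta}$. If $N$ is the number of $j$ such that
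$\fh(t_j,\gamma(t_j))>-\omega$, then on this event $0\ge\fh(2,0)\ge1-N\omega$. Taking
expectations gives $c/\omega\le Cm\omega^{-2}\pp(\omega)$. Let $m\to\infty$ and then
$\eta\downarrow0$.

For the first inequality, we show that each approach to the wall lowers a monotone quantity,
whose total decrease is small. Set $A=\log(1/\delta)$.

\medskip\noindent\emph{Step 1. A monotone quantity.}
Let $\fg(s)=\cF_{0,s}f_{0,[-A,A]}$ and $w(s,y)=\sup_x[\cL(s,y;1,x)+B(x)]$, with $B$ as in
(L4) and $w(1,\cdot)=B$. Then
\[
\Phi(s)=\sup_y\,[\fg(s,y)+w(s,y)]
\]
is nonincreasing on $[0,1]$. Also $E[\Phi(0)-\Phi(1)]\le CA$, by (L2) and \eqref{geo}.

Fix $\frac12\le s<s'=s+\delta^3\le1$. Write $w=w(s',\cdot)$ and
$\fg^\circ=\cG_{s,s'}\fg(s)$, so that $\Phi(s)=\sup(\fg^\circ+w)$. By (L2) and (L4), the
following hold outside an event of probability $O(\delta^{10})$. For $|x|\le2$,
$\fh(s,x)\ge-\delta$ implies $\fg(s,x)\ge-\delta$. For $|y|\le1$ and $|z|\ge3A$,
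\begin{equation}\label{far0}
\fg(s',z)\le-z^2/10\qquad\text{and}\qquad w(z)-w(y)\le z^2/10 .
\end{equation}
Call $y\in2\delta^2\mathbb Z\cap[-1,1]$ \emph{high} if $\fg^\circ(y)\ge2\delta$. By
\eqref{pos}, scaling and independence,
\begin{equation}\label{high}
P(y\text{ is high})\ge c\,\pp(\delta)-C\delta^{10}.
\end{equation}

\noindent\emph{Step 2. Dips.}
By (L2), (L3) and continuity, there is $\rho\in\,]0,1[$ such that, for each
$\tau\in[\frac12,1]$, with positive probability $\cG_{0,\tau}0\le b_0$ on $\R$. Here
\[
b_m(z)=-(1+2^{-m})\rho+(2-2^{-m})z^2/\rho .
\]
Let $Q$ and then $D$ be large constants. Set $h_j=\delta Q^j$, and let $n$ be the largest
integer with $Dh_n^2\le\frac12$. We say that $y$ has a \emph{dip at scale} $j\in\{1,\dots,n\}$
if $y+[Dh_j^2,3Dh_j^2]$ contains an interval of length $\rho h_j^2/2$ on which
$\cG_{s'-h_j^3,s'}0\le-\rho h_j/2$. On such an interval,
$\fg(s')\le\fg^\circ\le-\rho h_j/2$. We claim that
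\begin{equation}\label{dips}
P(y\text{ has dips at fewer than }n/2\text{ scales})\le C\delta^3 .
\end{equation}

Let slab $j$ be the time interval $[s'-h_j^3,s'-h_{j-1}^3]$, with $h_{-1}=0$. For $j\ge1$,
let $z_j$ be the first point of $y+[Dh_j^2,2Dh_j^2]$ such that the free evolution of $0$
across slab $j$ lies below $h_jb_0((\cdot-z_j)/h_j^2)$. Set $\chi_j=1$ if there is no such
point, and $\chi_j=0$ otherwise or if $j=0$. By ergodicity, $P(\chi_j=1)\le Q^{-20}$ for
$D$ large.

If $z_j$ exists and $1\le m\le j$, say that slab $j-m$ \emph{spoils} $j$ if the free
evolution across it does not map $h_jb_{m-1}((\cdot-z_j)/h_j^2)$ below
$h_jb_m((\cdot-z_j)/h_j^2)$. In the units of scale $j$, this slab has duration
$\tau\le Q^{-3m}$. Use (L2) with $\eta=\frac1{12}$. If $\Xi\le\tau^{-1/12}$, the free
evolution raises $b_{m-1}$ by at most $C_\rho\tau^{1/6}(1+z^2)$, which is less than
$b_m-b_{m-1}$ for $Q$ large. The point $z_j$ is determined by an earlier slab. So, given the
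past, the probability of spoiling is at most $C\exp(-cQ^{3m/8})$.

Let $N_i$ be the largest $m$ such that slab $i$ spoils $i+m$, or $0$ if there is none. For
$Q$ large, the conditional expectation of $Q^{8(N_i+\chi_i)}$, given the slabs that precede
slab $i$ in time, is at most $2$. If $z_j$ exists and $j$ is not spoiled, then there is a dip
at scale $j$. Hence at most $\sum_{i=0}^n(N_i+\chi_i)$ scales have no dip. This sum exceeds
$n/2$ with probability at most $2^{n+1}Q^{-4n}$, which proves \eqref{dips}.

\medskip\noindent\emph{Step 3. The decrease of $\Phi$.}
Condition on the landscape before time $s'$. Let $y$ be high, with dips at $n/2$ scales or
more, and choose one dip at each of these scales. Let $E_y$ be the event that, for
$|z-y|\le4A$,
\[
w(z)-w(y)\le
\begin{cases}
\delta&\text{if }|z-y|<\delta^2,\\
\rho h_j/2&\text{if $z$ is in the chosen dip at scale }j,\\
0&\text{otherwise.}
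\end{cases}
\]
Use (L4), with Lemma \ref{bm} to the right of $y$ and the reflection principle to the left.
Since $n\ge c\log(1/\delta)$, the conditional probability of $E_y$ is at least
$c\,\delta^{2-c_1}/A$, for some $c_1>0$.

No high point lies in a dip, so $E_y\cap E_{y'}$ forces $w(y)=w(y')$. These events are
therefore disjoint up to null sets. On $E_y$, if \eqref{far0} holds, then
$\Phi(s')\le w(y)+\delta\le\Phi(s)-\delta$. Summing over $y$ and using \eqref{high} and
\eqref{dips}, we get
\[
E[\Phi(s)-\Phi(s')]\ge cA^{-1}\delta^{1-c_1}\big(\pp(\delta)-C\delta^3\big)-C\delta^{10}.
\]
Add these inequalities over $\lfloor\delta^{-3}/2\rfloor$ consecutive intervals. This gives
$\pp(\delta)\le CA^2\delta^{2+c_1}+C\delta^3$.
\end{proof}

\section{Hypotheses, preliminaries and main results}\label{s3}

We assume throughout that $u_0$ is a Borel function with $0<\inf u_0\le\sup u_0<\infty$, and
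that $g$ satisfies the following condition.

\medskip\noindent$(\mathbf H_g)$ The function $g:\R_+\to\R_+$ is nondecreasing,
$v\mapsto vg(v)$ is locally Lipschitz, and $cv^p-C\le g(v)\le C(v^p+v^{p'})$ for some
$0<p\le p'$.

\medskip
Let $F_{s,t}f$ be the solution of \eqref{spde} on $\R$ at time $t$, started from $f\ge0$ at
time $s$. The datum $f$ may be random, but it is always independent of the noise after time
$s$. We write $F^J_{s,t}f$ for the solution on an interval $J$, extended by $0$, and
$F^{D,L}_{s,t}f$ in the case of Dbc on $D_L$. The maximal solution is
$U_s(t,x)=\lim_{N\to\infty}F_{s,t}N\,(x)$.

Let $Z(s,y;t,x)$ be the Green's function of \eqref{spde} with $g=0$ and $\ep=0$ \cite{AJRS},
and let $Z_{s,t}$ be the associated integral operator. Wu \cite{Wu} proved that
\begin{equation}\label{wu}
r^{-1}\log Z(r^3s,r^2y;r^3t,r^2x)\longrightarrow\cL(s,y;t,x)\qquad\text{as }r\to\infty,
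\end{equation}
in law, uniformly on compact subsets of $\{s<t\}$. The next properties follow from the
comparison principle (see the Appendix). The first three also hold on intervals.

\begin{description}
\item[\rm(F1)] $Ff$ is nondecreasing in $f$ and $\ep$. Further, $F(f+f')\le Ff+Ff'$, and
$F(\lambda f)\ge\lambda Ff$ for $\lambda\in[0,1]$. In particular, $|Ff-Ff'|\le F|f-f'|$.
\item[\rm(F2)] Let $v(\sigma)=e^{\ep(\sigma-s)}Z_{s,\sigma}f$. Then $F_{s,t}f\le v(t)$. On
the event that $v\le\delta$ throughout $[s,t]$, we have $F_{s,t}f\ge e^{-g(\delta)(t-s)}v(t)$.
\item[\rm(F3)] For $\theta>0$, $F_{s,t}(e^{\theta(t-s)}f)$ is at most the solution started
from $f$ with $\ep$ replaced by $\ep+\theta$.
\item[\rm(F4)] $F^{D,L}f\le Ff$, and $F^{D,L}f\le F^Jf$ for any $J\supset D_L$ and any of
the boundary conditions.
\item[\rm(F5)] For $q\ge2$, the $L^q(\Omega)$-norms of $F_{s,t}f(x)$ and $F^J_{s,t}f(x)$ are
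at most $C_q(1+\sup_y\|f(y)\|_{L^q(\Omega)})$, uniformly in $t$, $x$, $\ep$ and $|J|\ge1$.
Also, $E[\sup_{x\in[0,1]}U_0(t,x)]\le C$ for $t\ge2$.
\end{description}

We can now state the main results.

\begin{thm}\label{t1}
The limit $\zeta=\lim_{\delta\downarrow0}\log\pp(\delta)/\log\delta$ exists, and
$\beta=\zeta/2$ belongs to $]1,2]$. Let $q>0$ and $\xi=\min(t^{2/3},\ep^{-1})$. Then,
uniformly in $x$,
\[
E[u(t,x)^q]=\xi^{-\beta+o(1)}\qquad\text{as }\xi\to\infty .
\]
\end{thm}

Thus the moments decay like $t^{-2\beta/3+o(1)}$ when $\ep=0$. For small $\ep>0$, they equal
$\ep^{\beta+o(1)}$ at all times $t\ge\ep^{-3/2}$.

\begin{thm}\label{t2}
Let $q\ge1$, $x\in D_L$, $d=L-|x|$, and $\Delta=\sup_{t\ge0}E[|u(t,x)-u_L(t,x)|^q]$, under
any of the conditions Dbc, Mbc and Nbc.

(a) If $\ep d\le1$, then $\Delta\le d^{-\beta+o(1)}$ as $d\to\infty$. There is $c_0>0$ such
that in the case Dbc, for $x=0$ and $\ep L\le c_0$, we have $\Delta=L^{-\beta+o(1)}$.

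(b) For each $\eta>0$ there is $c>0$ such that, for all small $\ep>0$ and all
$d\ge\ep^{-1-\eta}$,
\[
\Delta\le\exp(-\ep^{-c}).
\]
\end{thm}

\begin{thm}\label{t3}
Let $r\to\infty$ and $\ep r^2\to\alpha\in[0,\infty[$. Then $r^{-1}\log u(r^3t,r^2x)$
converges in law to $\cF^\alpha_{0,t}0\,(x)$, locally uniformly in $x$ and jointly for any
finite set of times $t>0$.
\end{thm}

\begin{remark}\rm
(a) Without noise, and with $g(v)=v^p$, the stationary solution is the power $1/p$ of the
distance to the threshold. With noise, neither $p$ nor $q$ appears in the exponent. The
solution is typically very small, and its moments come from the rare places where it is of
order one.

(b) Proposition \ref{forget} shows that the initial condition is forgotten after a time
$\ep^{-3/2-\eta}$.

(c) We do not determine the value of $\beta$. The lower bound in Theorem \ref{t2}(a) is
proved only for Dbc, and we do not study the decay of $\Delta$ as $L\to\infty$ for fixed
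$\ep>0$.
\end{remark}

\section{Proof of Theorems \ref{t1} and \ref{t3}}\label{s4}

\noindent\emph{Proof of Theorem \ref{t3}.}
We prove more. For $f_r=e^{-ar}1_{r^2I}$, the function
$h_r(t,x)=r^{-1}\log F_{0,r^3t}f_r(r^2x)$ converges to $\cF^\alpha_{0,t}f_{a,I}(x)$, jointly
for finitely many $(t,a,I)$. For the maximal solution, the limit is $\cF^\alpha_{0,t}0$. The
theorem follows, because by (F1), $u$ lies between two constant multiples of $F_{0,t}1$.

By Skorohod's theorem, we may assume that \eqref{wu} holds almost surely along a given
sequence of values of $r$. We prove convergence in probability, with the notation of Lemma
\ref{approx}.

For the upper bound, (F5) gives $h_r(t_j,\cdot)\le o(1)$ on compact sets. Apply the first
inequality of (F2) between times $r^3t_j$ and $r^3t_{j+1}$. By \eqref{sheet}, (F5) and
Markov's inequality, the region $|y|\ge Dr^2$ contributes at most $e^{-cD^2r}$, with a
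probability that tends to $1$ as $D\to\infty$, uniformly for large $r$. On the remaining
region we use \eqref{wu}. By induction, $h_r(t_j,\cdot)\le\phi_j^\infty+o(1)$ on compact
sets. For the maximal solution, start the induction at $t_0=2r^{-3}$.

For the lower bound, fix $D$ and $\omega>0$. Apply Lemma \ref{green}(b) with $k^3=r^3t/m$,
and a union bound. For $m$ and then $r$ large, with probability close to $1$, the linear
evolution of $1_{[-Dr^2,Dr^2]}$ stays below $e^{\omega r}$ during each of the $m$ steps. At
the beginning of each step, truncate the solution at $e^{-2\omega r}$ and restrict it to
$[-Dr^2,Dr^2]$. By (F2), the evolution of this datum is at least $1-o(1)$ times its linear
evolution. Laplace's method and induction give
$h_r(t_j,\cdot)\ge\phi^D_j-2\omega-o(1)$ on compact sets. We conclude with Lemma
\ref{approx}. \qed

\medskip
For the moment, let $\zeta$ denote the $\limsup$ in Proposition \ref{bounds}. Define
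\[
\pi(k,R)=P\Big(\sup_{|x|\le k^2}U_0(R^3,x)\ge e^{-k}\Big).
\]
This is nonincreasing in $R$, because $U_0\le U_s$ for $s\ge0$.

\begin{prop}\label{upper}
For $0<\gamma<\zeta$, there are $k_0,M_*,\ep_0>0$ such that $\pi(k,R)\le(k/R)^\gamma$
whenever $k\ge k_0$, $R\ge M_*k$ and $\ep R^2\le\ep_0$. Moreover,
$\pp(\delta)=\delta^{\zeta+o(1)}$.
\end{prop}

\begin{proof}
Given $k_0\ge2$ and $\ep_0\le1$, let $\Pi(M)$ be the supremum of $\pi(k,Mk)$ over $k\ge k_0$
and $\ep\le\ep_0(Mk)^{-2}$. We claim that for $M,M'\ge1$ and $A\ge A_0$,
\begin{equation}\label{submult}
\Pi(2AMM')\le\Pi(M)\Pi(M')+Ce^{-cA},
\end{equation}
with constants that do not depend on $k_0$ or $\ep_0$.

Let $l=Mk$, $t=(2AM'l)^3$ and $s=t-l^3$. Consider the independent events
\[
E_1=\Big\{\sup_{|x|\le k^2}U_s(t,x)\ge e^{-k}\Big\},\qquad
E_2=\Big\{\sup_{|y|\le(Al)^2}U_0(s,y)\ge e^{-Al}\Big\}.
\]
Their probabilities are at most $\Pi(M)$ and $\Pi(M')$. By \eqref{sheet} and (F2), with
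probability at least $1-Ce^{-cA}$,
\[
\sup_{|x|\le l^2}U_0(t,x)\le\int_\R\exp\Big(\frac{Al}2-\frac{y^2}{8l^3}\Big)U_0(s,y)\,dy .
\]
Outside $E_2$, the region $|y|\le(Al)^2$ contributes less than $e^{-k}/2$. The contribution
of the other region has mean at most $e^{-cA^4l}$. Hence, up to probability $Ce^{-cA}$, the
event that defines $\pi(k,2AM'l)$ is contained in $E_1\cap E_2$. This proves \eqref{submult}.

Let $\gamma<\gamma_1<\zeta$. There are arbitrarily large $M_0$ with
$\pp(1/M_0)<M_0^{-\gamma_1}$. By the convergence just proved, with $\alpha=0$, we can then
choose $k_0$ and $\ep_0$ so that $\Pi(M_0)\le M_0^{-\gamma_1}$. Lemma \ref{iter} gives the
first assertion. Letting $k\to\infty$ with $\ep=0$, we get $\pp(\delta/2)\le\delta^\gamma$
for small $\delta$. This gives the second.
\end{proof}

We turn to lower bounds. Let $\cS(R)$ be the set of functions that are at least $e^{-R}$ on
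some interval $[z,z+1]\subset D_{R^2}$ with $z\in\mathbb Z$. We first show that the wall can
be approached at a polynomial cost.

\begin{lemma}\label{ladder}
There are constants $\kappa\ge16$, $k_1$ and $C$ with the following property. If
$k_1\le k\le R/(4\kappa)$, $t\in[R^3,8R^3]$, $|y|\le R^2$ and $f\in\cS(R)$, then
\[
P\big(F_{0,t}f\ge e^{-\kappa k}\text{ on }y+D_{k^2}\big)\ge(k/R)^C .
\]
\end{lemma}

\begin{proof}
We may take $\ep=0$. A step of scale $l$ and center $z$ occupies a time interval
$[s,s+l^3]$. Call it \emph{good} if $Z(s,\cdot\,;s+l^3,\cdot)\ge e^{l+1}$ on
$(z+D_{3l^2})^2$, and $Z_{s,\sigma}1_{z+D_{l^2}}\le e^{\kappa l/2}$ throughout the step. By
\eqref{pos}, \eqref{wu} and Lemma \ref{green}(b), we can choose $\kappa$ and $k_1$ so that
this has probability at least $c>0$ for all $l\ge k_1$.

Suppose that at the start of a good step, the solution is at least $e^{-a}$ on a unit
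subinterval of $z+D_{l^2}$. Apply (F2) to $e^{-\max(a,\kappa l)}$ times the indicator of this
subinterval. If $k_1$ is large, then at the end of the step the solution is at least
$e^{l-\max(a,\kappa l)}$ on $z+D_{3l^2}$.

Choose $l_i=l_0(1-1/\kappa)^i$, $0\le i\le m$, with $l_m=k$ and
$l_0\in[R/(4\kappa),R/(2\kappa)]$. We end with steps of these scales, centered at $y$. They
take a time at most $R^3/2$. We fill the preceding time with equal steps of a scale
$l\in[l_0/2,l_0]$. Their number lies between $4\kappa^3$ and $8(8\kappa)^3$. This is enough
to move the center to $y$, by at most $2l^2$ per step, and to reduce $a$ from $R$ to
$\kappa l_0$. The step of scale $l_i$ then reduces $a$ from $\kappa l_i$ to $(\kappa-1)l_i$.
There are $O(\log(R/k))$ steps, and they are independent.
\end{proof}

\begin{prop}\label{lower}
There is $c>0$ such that $P(F_{0,8R^3}f(0)\ge c)\ge R^{-\zeta-o(1)}$ as $R\to\infty$,
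uniformly in $f\in\cS(R)$ and $\ep$.
\end{prop}

\begin{proof}
Again take $\ep=0$. Fix $\eta>0$. For small $\delta$, let $A=\log(1/\delta)$ and
\[
\mathsf q=P\Big(\sup_{|x|\le\delta^2}\cF_{0,1}f_{\delta^\eta,[-A,A]}(x)\ge-\delta\Big).
\]
By scaling, $\pp(2^{-1/3}\delta)=P(\sup_{|x|\le\delta^2}\fh(2,x)\ge-\delta)$. Decompose at
time $1$, and use (L2) to discard the region $|y|>A$. This gives
\[
\pp(2^{-1/3}\delta)\le\mathsf q
+P\Big(\sup_{|y|\le A}\fh(1,y)\ge-\delta^\eta\Big)\,\pp(\delta)+C\delta^{10}.
\]
The probability on the right is at most
$CA\delta^{-2\eta}\pp(\delta^\eta)=\delta^{\eta(\zeta-2)+o(1)}$. Since $2<\zeta\le4$, the
last two terms are negligible. Hence $\mathsf q\ge2\delta^{\zeta+\eta}$ for small $\delta$.
Fix such a $\delta$.

Cover $[-A,A]$ by finitely many intervals $I_i$ of length $2(\delta^\eta/\kappa)^2$, and let
$r=\delta^\eta R$. Recall that $\cF$ commutes with maxima, and use the proof of Theorem
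\ref{t3}. For $R$ large, with probability at least $\delta^{\zeta+\eta}$, there is an $i$
such that
\[
F_{t,t+r^3}\big(e^{-\delta^\eta r}1_{r^2I_i}\big)\in\cS(2\delta r).
\]
The first such $i$ depends only on the noise after time $t$. We condition on this noise and
apply Lemma \ref{ladder} on $[0,t]$, with $k=\delta^\eta r/\kappa$. For $t\in[R^3,8R^3]$, we
obtain
\[
P\big(F_{0,t+r^3}f\in\cS(2\delta^{1+\eta}R)\big)\ge\delta^{\zeta+C\eta}.
\]
Iterate this until the scale falls below a large constant. Then use Lemma \ref{ladder} once
more, with $k=k_1$ and $y=0$. We take the smallest allowed $t$ at all stages but the first,
and choose the first so that the total time is $8R^3$. The resulting probability is at least
$c_\delta R^{-\zeta-C\eta}$, and $\eta$ is arbitrary.
\end{proof}

We say that an event holds \emph{with overwhelming probability} (w.o.p.) in a parameter $r$
if it fails with probability at most $\exp(-r^c)$, for some $c>0$ and all large $r$. This is
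preserved by intersecting polynomially many events with a common $c$. For $\ep>0$ and a small
fixed $\eta>0$, set
\begin{equation}\label{scales}
r=\ep^{-1/2},\qquad n=\lfloor r^\eta\rfloor,\qquad R=rn^4,\qquad L_1=r^2n^5 .
\end{equation}

\begin{lemma}\label{survive}
Uniformly in $t\ge R^3$, w.o.p.\ in $r$, we have
$F^{D,L_1}_{0,t}(e^{-R}1_{[0,1]})\ge e^{-R}$ on $[0,1]$.
\end{lemma}

\begin{proof}
For $\tau=k^3$ with $k\in[rn,2rn]$, let
$X=-R-\log\inf_{[0,1]}F^{D,L_1}_{0,\tau}(e^{-R}1_{[0,1]})$. We have $nk\ll\ep\tau\ll R$. By
Lemma \ref{green} with $A=n$ and by (F2), w.o.p.\ the corresponding solution on $\R$ is at
least $e^{-R+\ep\tau/2}$ on $[0,1]$. Since $L_1^2/\tau\gg R$, Lemma \ref{compare}(b) shows
that $X\le-1$ w.o.p.

Let $\tau$ be an integer. By (F1), (F2) and (F4), $X$ is at most a sum of $\tau$ copies of
$\log^-\inf_{[0,1]}v(1,\cdot)+g(\sup v)$. Here $v$ solves the linear equation, with $\ep=0$,
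on $[0,1]\times D_2$ with Dbc, starting from $1_{[0,1]}$. This variable is square integrable,
by Mueller's lower tail estimate \cite{M91,MN}. By the Cauchy--Schwarz inequality,
$E[(X+1)^+]\le\exp(-r^c)$.

Divide $[0,t]$ into a first step of a duration as above, followed by steps of a fixed integer
duration. Let $a_j$ be the smallest $a\ge R$ such that the solution is at least $e^{-a}$ on
$[0,1]$ after $j$ steps. Then $a_1=R$ w.o.p. By (F1), $a_{j+1}\le\max(R,a_j+X_j)$, where the
$X_j$ are independent copies of $X$. By the maximal ergodic inequality, for every $j$,
\[
P(a_j>R,\ a_1=R)\le P\Big(\sup_m\frac1m\sum_{i=1}^m(X_i+1)^+>1\Big)\le E[(X+1)^+].\qedhere
\]
\end{proof}

\noindent\emph{Proof of Theorem \ref{t1}.}
The assertions about $\zeta$ follow from Propositions \ref{bounds} and \ref{upper}. Let
$\gamma<\zeta$ and $l=(\ep_0\xi)^{1/2}$. Since $u(t)\le U_{t-l^3}(t)$, Proposition
\ref{upper} with $k=\log^2\xi$ gives
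\begin{equation}\label{tail}
P\big(u(t,x)\ge e^{-\log^2\xi}\big)\le\xi^{-\gamma/2+o(1)}.
\end{equation}
All moments of $u$ are bounded, so H\"older's inequality gives the upper bound.

Proposition \ref{lower}, applied to $u_0$, gives $E[u(t,x)^q]\ge t^{-\zeta/3-o(1)}$. This is
sufficient if $\ep=0$. If $\ep>0$, use the notation \eqref{scales}. For $t\le9R^3$, the same
bound is at least $\xi^{-\beta-C\eta}$. For $t>9R^3$, apply Lemma \ref{survive} and (F4) at
time $t-8R^3$, and then Proposition \ref{lower}. This again gives $\xi^{-\beta-C\eta}$, and
$\eta$ is arbitrary. \qed

\section{Proof of Theorem \ref{t2}}\label{s5}

We keep the notation \eqref{scales}. Fix $\gamma\in\,]2,\zeta[$ and an integer $a$ with
$a(\gamma-2)\ge2$. Set $l=r/n$ and $k=l/n^a$. By Lemma \ref{ladder}, there is an integer $b$,
which does not depend on $\eta$, such that
\begin{equation}\label{try}
P\big(F_{0,R^3}(e^{-R}1_{[0,1]})\ge e^{-k}\text{ on }[0,1]\big)\ge n^{-b}.
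\end{equation}
Set
\[
N=n^{b+1},\qquad T=(3N+2)R^3,\qquad T_*=n(T+1+r^3)+r^3,\qquad H=\lceil r^2n^{b+20}\rceil .
\]
Then $T_*\le r^3n^{b+16}$. Therefore Lemma \ref{compare} applies to lengths comparable to $H$
and times in $[1,2T_*]$, and $H^2/T_*\gg R$. We take $\eta$ so small that $H\le r^{5/2}$.

We first show that two solutions whose ratio is initially $e^R$ or more become comparable.

\begin{lemma}\label{ratio}
Let $u^+=U_0$ and $u^-(t)=F_{0,t}(e^{-R}1_{D_{4H}})$. Then w.o.p.,
$u^+(T+1)\le e^{6n}u^-(T+1)$ on $D_H$.
\end{lemma}

\begin{proof}
For $1\le i\le N$, \emph{round} $i$ consists of the times $t_j=3iR^3+jl^3$, $0\le j\le n$.
By Lemma \ref{survive} and (F5), w.o.p.\ we have $e^{-R}\le u^-\le u^+\le e^n$ on $D_{4H}$
at all the times $t_j$, $t_j-R^3$, $T$ and $T+1$.

\medskip\noindent\emph{Step 1. In each round, $u^+$ is generated by data far from the wall.}
Fix a round. Let $f_0=u^+(t_0)1_{D_{4H}}$ and
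\[
v_j=F_{t_{j-1},t_j}f_{j-1},\qquad f_j=v_j\,1_{\{v_j>e^{-k}\}}1_{D_{4H}} .
\]
We claim that $f_n=0$ w.o.p. Divide $\R$ into blocks of length $nl^2$. Say that a block is
\emph{open} at step $j$ if $U_{t_{j-1}}(t_j,\cdot)$ exceeds $e^{-k}$ somewhere on it. By
Proposition \ref{upper}, this has probability at most $n^{1+2a-a\gamma}\le1/n$. Different
steps are independent.

Every block on which $f_j$ is not identically zero is open. Moreover, \eqref{sheet} with
$A=n$ shows that w.o.p., $v_j\le e^{-n^2l/4}$ at all points of $D_{4H}$ whose distance from
the support of $f_{j-1}$ is at least $nl^2$. So $f_n\ne0$ requires a sequence of $n$ open
blocks, each equal or adjacent to the previous one. This has probability at most
$CH(3/n)^n$, and the claim follows.

Now $v_j\le f_j+e^{-k}1_{D_{4H}}+u^+(t_j)1_{D_{4H}^c}$. By (F1) and Lemma \ref{compare}(a),
w.o.p.,
\begin{equation}\label{decomp}
u^+(T)\le\sum_{j=1}^n\sum_{y=-4H}^{4H-1}F_{t_j,T}\big(e^{-k}1_{[y,y+1]}\big)+e^{-2R}
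\qquad\text{on }D_{2H}.
\end{equation}

\noindent\emph{Step 2. One of these data is produced by $u^-$.}
Partition $D_{2H}$ into intervals of length $1/H$, and fix one of them, $I$. Let
\[
G(t_j)=\max_{-4H\le y<4H}\int_IF_{t_j,T}\big(e^{-k}1_{[y,y+1]}\big)(x)\,dx .
\]
This variable depends only on the noise after time $t_j$. Fix $\lambda>0$, and reveal the
noise backwards in time. In each round, stop at the largest $t_j$ with $G(t_j)\ge\lambda$, if
there is one, and let $y$ be a maximizer. Call the round a \emph{success} if
\[
F_{t_j-R^3,t_j}\big(e^{-R}1_{[y,y+1]}\big)\ge e^{-k}\qquad\text{on }[y,y+1].
\]
By \eqref{try}, this has conditional probability at least $n^{-b}$, and it is decided before
we reach the preceding round. A success implies $\int_Iu^-(T)\ge\lambda$. The probability of
stopping in every round without any success is at most $(1-n^{-b})^N\le e^{-n}$.

Take a union bound over $I$ and over $\lambda=2^m$, $|m|\le4R$. By \eqref{decomp}, every
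round contains a time with $G(t_j)\ge(16nH)^{-1}\int_Iu^+(T)$. Hence w.o.p., for all $I$,
\begin{equation}\label{avg}
\int_Iu^+(T)\le32\,nH\int_Iu^-(T).
\end{equation}

\noindent\emph{Step 3. A pointwise bound.}
Apply \eqref{sheet} with unit scale and $A=n/2$. We find that w.o.p., for all $x\in D_H$, the
function $Z(T,\cdot\,;T+1,x)$ varies by a factor of at most $e^{2n+3}$ on each $I$. Let
$v=Z_{T,T+1}(u^-(T)1_{D_{2H}})$. By \eqref{avg}, (F2) and Lemma \ref{compare}(a),
$u^+(T+1)\le CnHe^{2n}v+e^{-2R}$ on $D_H$. By Lemma \ref{green}(b), w.o.p.\
$Z_{T,\sigma}1_{D_{2H}}\le e^n$ for $\sigma\le T+1$. So (F2), applied to
$e^{-3n}u^-(T)1_{D_{2H}}$, gives $u^-(T+1)\ge e^{-3n-1}v$. The lemma follows.
\end{proof}

A ratio $e^{6n}$ is small enough to be removed by a Cameron--Martin shift of the noise.

\begin{prop}\label{forget}
Let $f^-\le f^+$ be data whose moments of each order are bounded uniformly in space and in
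$r$. Suppose that $f^-\ge e^{-R}$ on $D_{4H}$ w.o.p. Then, for $r$ large,
\[
E\big[F_{0,T_*}f^+(0)-F_{0,T_*}f^-(0)\big]\le\exp(-r^c).
\]
\end{prop}

\begin{proof}
The left-hand side depends only on the two marginal laws. So we may drive the solution $u^+$
started from $f^+$ by $\dot W$, and the solution $u^-$ started from $f^-$ by another white
noise $\dot W'$. We make up to $n$ attempts, each of duration $T+1+r^3$.

During the first $T+1$ units of time of an attempt, the two noises are equal. By Lemmas
\ref{survive} and \ref{ratio}, w.o.p.\ $u^+\le e^{6n}u^-$ on $D_H$ at the end $s$ of this
period. On $[s,s+r^3]$, we couple the noises so as to maximize the probability that
\[
\dot W'=\dot W+\theta\,1_{D_H},\qquad\theta=6n/r^3 .
\]
The $L^2$-norm of this shift is $6n(2H/r^3)^{1/2}$, which tends to $0$. So this event has
probability at least $\frac12$, independently of the past. After its first occurrence, we use
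equal noises.

On this event, the Dirichlet problem on $D_H$ driven by $\dot W'$ is the one driven by
$\dot W$ with $\ep$ replaced by $\ep+\theta$. By (F4), (F3) and Lemma \ref{compare}(b),
w.o.p.,
\[
u^-(s+r^3)\ge F^{D,H}_{s,s+r^3}u^+(s)\ge u^+(s+r^3)-e^{-cH^2/r^3}\qquad\text{on }D_{H/4}.
\]
The remaining time lies in $[r^3,T_*]$. Apply (F1) and Lemma \ref{compare}(a) to the positive
part of $u^+-u^-$. This gives $u^+(T_*,0)\le u^-(T_*,0)+e^{-R}$ w.o.p. All the attempts fail
with probability at most $2^{-n}$, and the moment bounds complete the proof.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t2}.}
Translate $x$ to the origin, so that the interval contains $D_d$. Since all moments are
bounded, events of stretched exponentially small probability can be ignored.

(b) Choose the parameter in \eqref{scales} so small that $5H\le d$. For $t\le2T_*$, the bound
follows from Lemma \ref{compare}(b) and \eqref{unit}. For $t>2T_*$, let $s=t-T_*$. By Lemma
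\ref{compare}(b), we may replace $u_L(t,0)$ by $F_{s,t}[u_L(s)](0)$. Both this variable and
$u(t,0)$ lie between $F_{s,t}f^-(0)$ and $F_{s,t}f^+(0)$, where $f^-=u(s)\wedge u_L(s)$ and
$f^+=u(s)\vee u_L(s)$. By Lemma \ref{survive}, (F4) and (F5), Proposition \ref{forget}
applies. This proves (b) for $q=1$, and H\"older's inequality gives the other values of $q$.

(a) Fix $\eta>0$ and let $\tau=d^{3/2-\eta}$. For $t\le\tau$, the error is smaller than any
power of $d$, by Lemma \ref{compare}(b) and \eqref{unit}. For $t>\tau$, the same lemma shows
that w.o.p., both $u(t,0)$ and $u_L(t,0)$ are at most $U_{t-\tau}(t,0)+e^{-\sqrt d}$. As in
\eqref{tail}, their moments are at most $\tau^{-\zeta/3+o(1)}$. This proves the upper bound.

For the lower bound, we use the negative mean of the Tracy--Widom law, as is done for last
passage percolation in thin strips \cite{BGHH}. Let $h=D\sqrt L$ and
\[
X=\ep h^3+\log\Big(2L\sup_{x,y\in D_L}Z(0,y;h^3,x)\Big).
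\]
By \eqref{sheet}, $X/h$ has exponential tails, uniformly in $L$. By \eqref{wu} and (L3), we
can choose $D$ large and then $c_0$ small so that $E[X/h]\le-c$ for large $L$. By (F4) and
(F2), in the case Dbc, $\log\sup u_L(mh^3,\cdot)$ is at most $\log\sup u_0$ plus a sum of $m$
independent copies of $X$. Take $m=\lfloor L^\eta\rfloor$ and $t=mh^3$. By Chernoff's bound,
$E[u_L(t,0)^q]$ is smaller than any power of $L$. On the other hand, Theorem \ref{t1} gives
$E[u(t,0)^q]\ge L^{-\beta-C\eta}$. \qed

\section{Comparing solutions on $[-L,L]$ and on $\R$}\label{s6}

The next lemma extends the Gaussian localization estimate of \cite{CDS} to times of order
almost $L^{3/2}$.

\begin{lemma}\label{compare}
Fix $\eta>0$. Suppose that $1\le\tau\le L^{3/2-\eta}$ and $\ep\tau^2\le L^{2-\eta}$. The
following statements hold w.o.p.\ in $L$.

(a) If $\sup_yE[f(y)]\le C$, and w.o.p.\ $f\le e^{-cL^2/\tau}$ on $D_{L/2}$, then
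$F_{0,\tau}f\le e^{-c'L^2/\tau}$ on $D_{L/4}$.

(b) If $\sup_y\|f(y)\|_{L^q(\Omega)}\le C_q$ for all $q$, and $J\supset D_L$ carries any of
the boundary conditions, then $|F^J_{0,\tau}f-F_{0,\tau}f|\le e^{-c'L^2/\tau}$ on $D_{L/4}$.
\end{lemma}

\begin{proof}
(a) Apply \eqref{sheet} with $k=\tau^{1/3}$ and $A=L^{2-\eta/2}\tau^{-4/3}\ge L^{\eta/2}$.
Then w.o.p., for $|x|\le L/4$ and all $y$,
\[
e^{\ep\tau}Z(0,y;\tau,x)\le\exp\Big(\frac{3L^{2-\eta/2}}\tau-\frac{(x-y)^2}{4\tau}\Big).
\]
This bounds the contribution of $D_{L/2}$. For $|y|>L/2$ we have $(x-y)^2\ge y^2/4$, and the
integral of $e^{-y^2/(16\tau)}f(y)$ over this region has mean at most
$C\sqrt\tau\,e^{-L^2/(64\tau)}$. Since $L^2/\tau\ge\sqrt L$, Markov's inequality gives (a).

(b) First consider $t\le2$. Let $w(t,y)$ be the mean of $F^J_{0,t}f(y)-F^{D,L}_{0,t}f(y)$, or
of the same difference with $F$ in place of $F^J$. This difference is nonnegative by (F4),
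and $w\le C$ by (F5). Because $vg(v)$ is nondecreasing, $w$ satisfies
$\partial_tw\le\frac12\partial_y^2w+2w$ weakly in $]-L,L[$, with zero initial condition. By
the maximum principle,
\begin{equation}\label{unit}
E\big[|F^J_{0,t}f(y)-F_{0,t}f(y)|\big]\le Ce^{-cL^2},\qquad t\le2,\ |y|\le L/2 .
\end{equation}
For $t\in[1,2]$, the spatial increments of both solutions satisfy the usual H\"older moment
bounds \cite{Walsh}, uniformly in $L$. By interpolation and Kolmogorov's criterion,
\eqref{unit} then remains true with a supremum over $D_{L/2}$ inside the expectation.

Choose $0=s_0<\dots<s_m=\tau$ with gaps in $[1,2]$, and let
$e_j=|F^J_{0,s_j}f-F_{s_{j-1},s_j}F^J_{0,s_{j-1}}f|$, where $F^J_{0,0}f=f$. By (F1),
\[
|F^J_{0,\tau}f-F_{0,\tau}f|\le\sum_{j=1}^mF_{s_j,\tau}e_j .
\]
Each $e_j$ has bounded mean, and w.o.p.\ is at most $e^{-cL^2}$ on $D_{L/2}$. We conclude by
(a).
\end{proof}

\section{Appendix}

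\noindent\emph{Properties of the solution}\smallskip

We use the comparison principle \cite{M91,Shiga,DMP}: two equations with the same Lipschitz
noise coefficient, and with ordered data and ordered Lipschitz drifts, have ordered
solutions. The drifts may be random and adapted.

First replace $g$ by $g(\cdot\wedge N)$. Then $Ff+Ff'$ is a supersolution and $\lambda Ff$ is
a subsolution, which gives (F1). For (F2), compare with the linear equations with rates $\ep$
and $\ep-g(\delta)$, the latter until $v$ exceeds $\delta$. For (F3), note that
$e^{-\theta(t-\sigma)}F_{s,\sigma}(e^{\theta(t-s)}f)$, $\sigma\le t$, is a subsolution for
the rate $\ep+\theta$. Property (F4) holds because solutions are nonnegative.

For each $\Lambda$, the drift is at most $C_\Lambda-\Lambda u$ when $N$ is large. If
$\Lambda$ is large enough in terms of $q$, Burkholder's inequality bounds the
$L^q(\Omega)$-norm of the solution with this drift, uniformly in time. Here we use that the
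squared $L^2$-norms of the deterministic Green's functions are at most $C(1+t^{-1/2})$
\cite{CDS}.

As $N\to\infty$, the solutions decrease to a mild solution of \eqref{spde}, which inherits
these properties. Any other nonnegative solution with locally bounded moments lies below it,
and Gronwall's lemma, applied to the mean of the difference, shows that the two are equal.

Finally, for constant initial data the mean $m(t)$ does not depend on $x$, and Jensen's
inequality gives $m'\le Cm-cm^{1+p}$. Hence $E[U_0(1,x)]\le C$. The last assertion of (F5)
follows from $U_0(t)\le eZ_{t-1,t}U_{t-2}(t-1)$ and the standard bound
\begin{equation}\label{kol}
E\Big[\sup_{t\in[1,2],\,x\in[0,1]}Z(0,y;t,x)\Big]
+E\Big[\sup_{t\le1,\,x\in[0,1]}Z_{0,t}1_{[y,y+1]}(x)\Big]\le Ce^{-cy^2}.
\end{equation}

\noindent\emph{Tail estimates for the Green's function}

\begin{lemma}\label{green}
For $k,A\ge1$, each of the following holds with probability at least $1-Ce^{-cA}$.

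(a) For all $x,y\in\R$,
\begin{equation}\label{sheet}
\Big|k^{-1}\log Z(0,k^2y;k^3,k^2x)+\tfrac12(x-y)^2\Big|\le A+C\log(2+|x|+|y|).
\end{equation}

(b) For all $t\le k^3$ and $x\in\R$, $Z_{0,t}1_{D_{k^2}}(x)\le e^{Ak}$.
\end{lemma}

\begin{proof}
(a) Let $S(y,x)=k^{-1}\log Z(0,k^2y;k^3,k^2x)$. By \cite[Section 4]{CGH},
$P(\sup_{|x|\le2}|S(0,x)|>A)\le Ce^{-cA^{3/2}}$, uniformly in $k\ge1$. The law of $S$ is
symmetric in the two variables, and $S(y,x)+\frac12(x-y)^2$ is stationary in each of them.
Since $Z$ is totally positive \cite{AJRS}, for $x,y\in[-1,1]$ we have
\[
S(y,1)+S(1,x)-S(1,1)\le S(y,x)\le S(y,-1)+S(1,x)-S(1,-1).
\]
This gives the estimate on one square, and a union bound over squares gives \eqref{sheet}.

(b) We argue as for L\'evy's maximal inequality. Let $M_t=\int Z_{0,t}1_{D_{k^2}}(x)\,dx$. By
(a), $P(M_{2k^3}>e^{Ak})\le Ce^{-cA}$. Also, for each $y$ and each $j\le k^3$, we have
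$\int Z(j,y;2k^3,x)\,dx\ge e^{-Ck}$ with probability at least $\frac34$. Therefore, given the
noise up to time $j$, $M_{2k^3}\ge\frac12e^{-Ck}M_j$ with probability at least $\frac12$.
Stopping at the first integer $j$ at which $M_j$ is large gives
$P(\max_{j\le k^3}M_j>e^{Ak})\le Ce^{-cA}$.

By \eqref{kol}, the supremum of the solution over $[j+1,j+2]\times\R$ has conditional mean at
most $CM_j$, and its supremum over $[0,1]\times\R$ has mean at most $Ck^2$. Markov's
inequality completes the proof.
\end{proof}

\noindent\emph{A Brownian estimate}

\begin{lemma}\label{bm}
For $\rho\in\,]0,1[$, there is $c>0$ with the following property. Let $t_1\ge1$,
$t_{i+1}\ge4t_i$ and $T\ge4t_m$, and let $I_i\subset[t_i,3t_i]$ be intervals of length
$\rho t_i$. A standard Brownian motion $X$ satisfies
\[
X\ge-1\text{ on }[0,1],\qquad X\ge-\rho\sqrt{t_i}\text{ on each }I_i,\qquad
X\ge0\text{ on }[1,T]\setminus\textstyle\bigcup_iI_i,
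\]
with probability at least $c(1+c)^m/\sqrt T$.
\end{lemma}

\begin{proof}
Let $K\ge2$. Discarding some of the intervals decreases the probability. So, at the price of
dividing $m$ by a constant that depends on $K$, we may assume that $t_i\ge K^2s_i$, where
$s_1=1$ and $s_{i+1}=3t_i$. Let $M_i$ be the expectation of $X(s_i)$ on the event that the
constraints hold up to time $s_i$ and $0<X(s_i)\le K\sqrt{s_i}$. Then $M_1\ge c$.

Start from $x\in\,]0,K\sqrt{s_i}]$ at time $s_i$, and note that $x\le\sqrt{t_i}$. The paths
that stay positive contribute at least $x(1-C/K^2)$ to $M_{i+1}$, because weighting them by
$X$ produces a three-dimensional Bessel process. Other admissible paths stay positive until
$I_i$, enter it with a value in $[\sqrt{t_i},2\sqrt{t_i}]$, hit $0$ during $I_i$, and end in
$[\sqrt{t_i},2\sqrt{t_i}]$. These have probability at least $c_1x/\sqrt{t_i}$, where $c_1$
depends only on $\rho$. For $K$ large, it follows that $M_{i+1}\ge(1+c_1/2)M_i$.

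Finally, from $x\le K\sqrt{s_{m+1}}$ at time $s_{m+1}$, the probability of staying positive
until time $T$ is at least $cx/\sqrt T$.
\end{proof}

\noindent\emph{A submultiplicative lemma}

\begin{lemma}\label{iter}
Let $\Pi:[1,\infty[\,\to[0,1]$ be nonincreasing and satisfy \eqref{submult}. Let
$0<\gamma<\gamma_1$. Suppose that $\Pi(M_0)\le M_0^{-\gamma_1}$ for some $M_0$ that is large
enough in terms of $\gamma$, $\gamma_1$ and the constants in \eqref{submult}. Then
$\Pi(M)\le M^{-\gamma}$ for all large $M$.
\end{lemma}

\begin{proof}
Fix $\gamma_2\in\,]\gamma,\gamma_1[$ and an integer $m$, and let $A=\log^2M_0$. For $M_0$
large, iterating \eqref{submult} gives $\Pi((2AM_0)^j)\le2M_0^{-\gamma_1j}$ for $j\le3m$. Let
$N=(2AM_0)^m$. If $m$ and then $M_0$ are large, monotonicity yields
$\Pi(M)\le\frac12M^{-\gamma_2}$ on $[N,N^3]$.

Every $M\ge N$ is a term of a sequence $M_{i+1}=2M_i^2\log^2M_i$ with $M_1\in[N,N^3]$. Apply
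\eqref{submult} with $A=\log^2M_i$. By induction,
$\Pi(M_i)\le\frac12M_1^{-\gamma_22^{i-1}}$. Since
$\log M_i\le2^{i-1}(\log M_1+C\log\log M_1)$, the lemma follows.
\end{proof}

\end{document}
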